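# Exact renormalization with a codimension-one fixed point for the break-up of invariant tori with three frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Hamiltonians with three degrees of freedom and frequencies in the totally real cubic field $\mathbb Q(T)$, where $T^3-qT^2+pT+1=0$. For every large integer $p$ and a suitable integer $q$, we define a renormalization transformation that involves no truncation. We prove that it has a non-trivial hyperbolic fixed point with one unstable direction. The stable manifold cuts a three-resonance family of Hamiltonians along an analytic surface, on which the invariant torus exists but is not smoothly conjugate to a linear flow. The proof uses no computer.

## I. INTRODUCTION

This paper concerns invariant tori with frequency vector
$$\boldsymbol\omega_0=2\pi\,(T^{-1},\;T^{-1}+T-q,\;T^{-1}+T-q-1),$$
where $T$ is the largest root of
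$$x^3-qx^2+px+1=0 .\tag{1.1}$$
Here $p$ and $q$ are large integers, with $q$ of order $p^2$. The polynomial has no root $\pm1$, so it is irreducible and $\boldsymbol\omega_0$ is incommensurate. We write its other roots as $a>0$ and $-1/(aT)$, and consider the Hamiltonians
$$H=\boldsymbol\omega_0\cdot\mathbf A+\tfrac12(\boldsymbol\Omega\cdot\mathbf A)^2+V(\boldsymbol\varphi),\qquad V=-\sum_{i=1}^3f_i\cos\varphi_i,\tag{1.2}$$
with $\boldsymbol\Omega=(1,\Lambda,\Lambda)$ and $\Lambda=1+1/a$.

The variables $(\boldsymbol\varphi,\boldsymbol\Omega\cdot\mathbf A)$ obey closed equations. In these variables a torus of frequency $\boldsymbol\omega_0$ is the image of $\boldsymbol\vartheta\mapsto(\boldsymbol\vartheta+\boldsymbol\Omega h,\ \boldsymbol\omega_0\cdot\partial h)$, where $h:\mathbb T^3\to\mathbb R$ solves
$$(\boldsymbol\omega_0\cdot\partial)^2h+\boldsymbol\Omega\cdot\partial V(\boldsymbol\vartheta+\boldsymbol\Omega h)=0.\tag{1.3}$$
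KAM theory gives an analytic solution for small $V$ [2]. Renormalization aims to describe the loss of this regularity by a hyperbolic invariant set.

Near the integrable fixed point, Koch constructed an exact renormalization in any dimension [3]. For two frequencies and the golden mean, he gave computer-assisted proofs of a non-trivial fixed point, of critical tori, and of hyperbolicity for a related operator [4]. For three frequencies, the non-trivial dynamics has been studied by approximate schemes [1,5] and numerically [6,7]. Chandre and MacKay [1] treated the field $\mathbb Q(2\cos(2\pi/7))$, keeping three resonances and averaging the quadratic term. They found a hyperbolic fixed point with a codimension-one stable manifold, and asked for an exact transformation with the same behavior. We know of no earlier proof of a non-trivial fixed point for an exact renormalization of analytic three-frequency systems. We obtain one for infinitely many cubic frequency vectors.

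**Theorem.** *For every sufficiently large $p$ there is an integer $q=(1.228\ldots)p^2+O(p)$ with the following properties.*

1. *The exact transformation $\mathcal R$ of Sec. II is holomorphic on an open subset of a Banach space and has a real fixed point $F_*$. The spectrum of $D\mathcal R(F_*)$ consists of a simple eigenvalue $\delta=(3.225\ldots+o(1))\,p$ and a subset of the disc $|\lambda|\le1/2$.*
2. *After one renormalization step, the family (1.2) crosses the stable manifold of $F_*$ transversally, along a real analytic surface $\Sigma$ of dimension two in the space of $(f_1,f_2,f_3)$.*
3. *On $\Sigma$, Eq. (1.3) has a continuous solution $h$, unique up to translation, which defines an embedded invariant torus. It is not Hölder continuous with any exponent larger than $C/\ln p$, where $C$ is independent of $p$. In particular, $H$ has no smooth KAM torus of frequency $\boldsymbol\omega_0$.*

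The theorem does not cover the particular vector of Ref. [1], and we give no explicit lower bound on $p$. The transformation acts on equations of motion in Lagrangian form, rather than on Hamiltonians.

The torus lies close to the separatrix of the resonance $\varphi_1$, so its orbits are trains of widely spaced kinks. We eliminate everything except the positions of the kinks, and show that these obey an equation of the original type. To leading order this equation is Chirikov's whisker map [8], or the chain of repelling solitons in a pinning potential [9]. The elimination is a Lyapunov–Schmidt reduction of the kind used for multi-pulse solutions [10]. The selection of dominant harmonics by contour shifts is familiar from separatrix splitting [11]. The additional ingredient is a choice of $q$ that places a Melnikov integral close to one of its zeros. This removes a second unstable direction.

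One step changes the angles by the unimodular matrix
$$\tilde N=-\begin{pmatrix}p-1&1&0\\p+q-1&0&1\\p+q&0&1\end{pmatrix},$$
for which $\tilde N\boldsymbol\omega_0=\boldsymbol\omega_0/T$ and $\tilde N\boldsymbol\Omega=-aT\,\boldsymbol\Omega+\boldsymbol\omega_0/2\pi$. Its characteristic polynomial is $\lambda^3+p\lambda^2-q\lambda+1$. The polynomial of Ref. [1] is the case $(p,q)=(-1,2)$.

We fix
$$b=\tfrac5{13},\quad \theta=\arccos b\approx1.176,\quad g(\eta)=\operatorname{artanh}\sin\eta,\quad s=\theta-b\,g(\theta)=\theta-b\ln5\approx0.557 .$$
These constants satisfy
$$2b<1,\qquad 2s<\theta<3s.\tag{1.4}$$
Set
$$\varepsilon=\frac{2s/b-\pi b}{p},\quad T_*=\frac{2\pi s}{\varepsilon^2},\quad \ell=\ln\frac1\varepsilon,\quad \zeta=e^{-2\pi/\varepsilon},\quad\alpha=2\pi a,\quad T_0=q-a .$$
We take $|q-T_*|\le C_0/\varepsilon$, with a large fixed $C_0$. Equation (1.1) gives
$$\Lambda=\frac{\pi b}{\varepsilon}+O(1),\quad \alpha=\frac{2\varepsilon}b+O(\varepsilon^2),\quad \frac{d\Lambda}{dq}\asymp\varepsilon,\quad aT_0=\Lambda+p-1,\quad T-T_0=\frac1{aT}.\tag{1.5}$$
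All asymptotics refer to $p\to\infty$, and $u\preceq\zeta^c$ means $|u|\le\zeta^{c-o(1)}$.

## II. DEFINITION OF THE RENORMALIZATION TRANSFORMATION

### A. The space of equations

Denote time by $n$ and put $\phi=\Lambda x-\alpha n+\psi$, where $\psi$ is a constant. With a suitable origin of time, an orbit of (1.2) has $\boldsymbol\varphi=(x,\phi,\phi-2\pi n)$, and
$$\ddot x+\sigma^2\sin x+k_0\sin\phi+k_1\sin(\phi-2\pi n)=0,\tag{2.1}$$
with $(\sigma^2,k_0,k_1)=(f_1,\Lambda f_2,\Lambda f_3)$.

The first renormalization step turns (2.1) into a difference equation, and the later steps stay among the equations
$$\mathcal E_n(x,\psi)\equiv\Delta_\beta x_n+K\sin x_n+k\sin\phi_n+R_n(x,\psi)=0,\qquad n\in\mathbb Z.\tag{2.2}$$
Here
$$\Delta_\beta x_n=\beta^{-1}\big(e^{-\beta(x_n-x_{n-1})}-e^{-\beta(x_{n+1}-x_n)}\big),\qquad R_n=\sum_{r\ge1}R^r(x_{n-r},\dots,x_{n+r},\psi-\alpha n),$$
and $\Delta=\Delta_0$ is the second difference.

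Each $R^r$ is bounded and holomorphic on the convex domain $\mathcal D_r$ defined by
$$|\operatorname{Im}x_m|<4,\qquad|x_{m+1}-x_m|<1,\qquad|\operatorname{Im}(\Lambda x_m+\psi)|<S\equiv2\pi(s-\gamma)/\varepsilon .$$
The small constant $\gamma>0$ is fixed in Sec. II D. We require each $R^r$ to be

- invariant under $\psi\mapsto\psi+2\pi$ and under $(x,\psi)\mapsto(x+2\pi,\psi-2\pi\Lambda)$;
- odd under the reversal $(x_m,\psi)\mapsto(-x_{-m},-\psi)$.

Equation (2.2) is also covariant under the shift $(x_n,\psi)\mapsto(x_{n+1},\psi-\alpha)$. With the norm $\|R\|=\sum_re^r\sup|R^r|$, the quadruples $F=(K,k,\beta,R)$ form a Banach space.

Write $K=2\cosh\sigma-2$, $\sigma=\varepsilon+\xi/T_*$ and $k=\zeta^se^y$. The domain of $\mathcal R$ is
$$\mathcal B:\qquad|\xi|<\ell^2,\quad|y|<\ell^2,\quad|\beta|<1,\quad\|R\|<\zeta^{3\gamma}.$$
On $\mathcal B$ we have $ke^S\preceq\zeta^\gamma$.

Let $\mathcal E^0$ be the average of $\mathcal E$ over $\psi$. By symmetry it vanishes at $x\equiv\pm\pi$. Its linearization $L_\infty$ at these points is a convolution, which multiplies $e^{\lambda n}$ by an even function $2\cosh\lambda-2-K+O(\Lambda\|R\|)$. By Rouché's theorem, the only zeros of this function with $|\operatorname{Re}\lambda|\le2\varepsilon$ and $|\operatorname{Im}\lambda|\le\pi$ are simple zeros $\pm\tilde\sigma$, where $\tilde\sigma=\sigma+O(\varepsilon^{-2}\|R\|)$.

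We write the construction for (2.2). It applies to (2.1), with $\sigma$, $k_0$ and $k_1$ in the same ranges as $\sigma$ and $k$, on replacing sums over $n$ by integrals and differences by derivatives. In that case $\beta=R=0$ and $\tilde\sigma=\sigma$.

### B. Elimination

The pendulum kink is $X_0(\tau)=4\arctan e^{\tilde\sigma\tau}-\pi$. Let $J$ be an interval of integers, possibly $\mathbb Z$. To complex positions $(t_j)_{j\in J}$ we associate
$$\bar x_n=2\pi j+X_0(n-t_j)+\sum_{i>j}[X_0(n-t_i)+\pi]+\sum_{i<j}[X_0(n-t_i)-\pi],$$
which does not depend on the choice of $j\in J$. Put $Y_j=\operatorname{sech}\tilde\sigma(n-t_j)$, $\chi_j=Y_j^3$ and $\langle u,v\rangle=\varepsilon\sum_nu_nv_n$.

To allow later use of Schwarz's lemma, we assume less than $F\in\mathcal B$ in this subsection. We keep the bounds on $\xi$ and $\beta$. We assume that $k\sin\phi+R$ has norm at most $\varepsilon^{10}$ when $S$ is replaced by $2\pi s_1/\varepsilon$, for some $s_1\in[s/2,s-\gamma]$.

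Let $\eta_j=\varepsilon\operatorname{Im}t_j$ and $\upsilon=\varepsilon\operatorname{Im}\psi/2\pi$. We call $(t,\psi)$ *admissible* if
$$|t_{j+1}-t_j-T_*|<T_*^{3/4},\quad|\eta_j|<\theta,\quad|\upsilon|<s_1-\sqrt\varepsilon,\quad|\upsilon-b\,g(\eta_j)|<s_1-\sqrt\varepsilon .\tag{2.3}$$
For real $w$ and $|\eta|<\pi/2$,
$$\operatorname{Im}\,4\arctan e^{w+i\eta}=2\operatorname{artanh}(\sin\eta/\cosh w).\tag{2.4}$$
Hence $\operatorname{Im}X_0(n-t_j)$ lies between $0$ and $-2g(\eta_j)$, up to $O(\varepsilon\ell^2)$. So $\bar x$ lies in the domain of $R$, with a margin of order $\varepsilon^{-1/2}$ in $\operatorname{Im}\phi$. If $k=R=0$, the last three conditions in (2.3) can be replaced by $|\eta_j|<1.3$.

Fix $\kappa<1$. A *weight* is a positive sequence with $|\ln(W_{n+1}/W_n)|\le\kappa\varepsilon$. We use the norms
$$\|u\|_W=\sup_n|u_n|/W_n,\qquad\|u\|_{W,2}=\|u\|_W+\varepsilon^{-1}\|\nabla u\|_W+\varepsilon^{-2}\|\Delta u\|_W,$$
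where $\nabla$ is the first difference. For sequences indexed by $j$, the weight is evaluated at the site nearest to $t_j$.

**Lemma 1.** *Let $(t,\psi)$ be admissible.*

*(a) Let $L$ be an average of linearizations of $\mathcal E$ at points $\bar x+v$ with $\|v\|_{1,2}\le\varepsilon^{3/4}$. For every weight, the problem*
$$\varepsilon^{-2}Lu-\sum_jm_j\chi_j=f,\qquad\langle\chi_j,u\rangle=c_j\tag{2.5}$$
*has a unique solution of finite norm, and $\|u\|_{W,2}+\|m\|_W\le C_\kappa(\|f\|_W+\|c\|_W)$.*

*(b) There is a unique pair $(u^J,\mu^J)$, with $\|u^J\|_{1,2}\le\varepsilon^{3/4}$ and $\mu^J$ bounded, such that*
$$\mathcal E(\bar x+u^J,\psi)=\varepsilon^2\sum_j\mu_j^J\chi_j,\qquad\langle\chi_j,u^J\rangle=0.\tag{2.6}$$
*This pair is $O(\varepsilon)$, is holomorphic in the data, and respects the symmetries.*

*(c) Let $r\ge1$ and $[1-r,r-1]\subset J'\subset J$. Then $|\mu_0^J-\mu_0^{J'}|\le\zeta^{\kappa sr}$.*

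*Proof.* (a) Put $\tilde K=2\cosh\tilde\sigma-2$ and
$$U_j=\frac{2\cosh\tilde\sigma\,\sinh^2\tilde\sigma}{Y_j^{-2}+\sinh^2\tilde\sigma}.$$
Then $(\Delta-\tilde K+U_j)Y_j=0$ exactly. For (2.1), take $\tilde K=\sigma^2$ and $U_j=2\sigma^2Y_j^2$.

Since $\cos X_0=2Y^2-1$, the operator $L$ differs from $\Delta-\tilde K+\sum_jU_j$ by $o(\varepsilon^2)$, as a map from $\|\cdot\|_{W,2}$ to $\|\cdot\|_W$. Indeed, the nonlinear part of $\Delta_\beta$ contributes $O(\varepsilon^3)$, and Cauchy's estimate for $k\sin\phi+R$ costs only a factor $\Lambda$. By a Neumann series it suffices to treat this reference operator.

For one kink, pairing with $Y$ gives
$$m=-\langle Y,f\rangle/\langle Y,\chi\rangle,\qquad\langle Y,\chi\rangle\to\int\operatorname{sech}^4=\tfrac43.\tag{2.7}$$
With $u=Yv$, the equation becomes
$$Y_nY_{n+1}(v_{n+1}-v_n)=\varepsilon^2\sum_{i\le n}Y_i(f+m\chi)_i=-\varepsilon^2\sum_{i>n}Y_i(f+m\chi)_i .$$
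Use the first sum to the left of the kink and the second to the right. Because $\kappa<1$, each is $O(\varepsilon|Y_n|W_n)\|f\|_W$. A second summation, starting at the kink, bounds $u$ and $\nabla u$, and the equation bounds $\Delta u$. The constraint fixes the remaining multiple of $Y$.

For several kinks, let $I_j$ be the block of sites closest to $t_j$, and choose $0<\kappa'<1-\kappa$. Solve the one-kink problem with data $(f1_{I_j},c_j)$ in the weight $We^{-\kappa'\varepsilon\operatorname{dist}(n,I_j)}$, and add the solutions. The cross terms $\varepsilon^{-2}U_iu_j$ and $\langle\chi_i,u_j\rangle$, with $i\ne j$, have relative norm $O(e^{-\kappa'\varepsilon T_*/3})$. This gives a right inverse.

For uniqueness, regard a solution of the homogeneous problem as a solution of the problem for kink $j$, forced by the other kinks. In the weight $We^{\kappa'\varepsilon\operatorname{dist}(n,I_j)}$ this forcing is $o(1)$ times the norm of the solution. Taking the supremum over $j$ shows that this norm is zero.

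(b) We have $\mathcal E(\bar x)=O(\varepsilon^3)$. Apply the contraction principle, using (a) with $W=1$. The symmetries follow from uniqueness.

(c) Let $d\ge rT_*(1-o(1))$ be the distance from $t_0$ to the nearest kink in $J\setminus J'$. Take $W_n=e^{\kappa''\varepsilon(|n-\operatorname{Re}t_0|-d)}$ with $\kappa<\kappa''<1$. Then $\|\bar x^J-\bar x^{J'}\|_{W,2}\le C$, so
$$\|\mathcal E(\bar x^{J'}+u^J)-\mathcal E(\bar x^J+u^J)\|_W\le C\varepsilon^2.$$
The terms $\mu_j^J\chi_j$ with $j\notin J'$ also have bounded $W$-norm. Hence $(u^J-u^{J'},\mu^J-\mu^{J'})$ solves (2.5) for $J'$, with $c=0$ and $\|f\|_W\le C$. Apply (a), and recall that $e^{-\varepsilon T_*}=\zeta^s$. ∎

### C. The force on a kink

Now let $F\in\mathcal B$. We call $(t,\psi)$ *central* if the spacing condition in (2.3) holds, $|\eta_j|<s$ and $\operatorname{Im}\psi=O(1)$. By the convexity of $g$ and (1.4),
$$b\,g(s)\le s(\theta-s)/\theta<2s/3 .$$
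So central points are admissible for every $s_1\ge2s/3$.

When $k=R=0$, the one-kink solution of (2.6) has the form $X(n-t)$. The function $X$ is odd and holomorphic for $|\varepsilon\operatorname{Im}\tau|<1.3$, and depends only on $(\sigma,\beta)$. Define
$$D=\int X'\chi\,d\tau=\tfrac83+o(1),\qquad M_m=\int X'(\tau)\,e^{i\Lambda X(\tau)-i(\alpha+2\pi m)\tau}\,d\tau .$$
Below, $c_0>0$ denotes a constant that does not depend on $\gamma$, once $\gamma$ is small.

**Lemma 2.** *Let $\psi_0=\psi-\alpha t_0$. At central points,*
$$\mu_0^{\{0\}}=B_0\sin\psi_0+B_1\sin(\psi_0-2\pi t_0)+O(\zeta^{s+c_0}),$$
*where the Fourier coefficients $B_0$ and $B_1$ satisfy*
$$B_m-\frac{kM_m}{\varepsilon^2D}\preceq\zeta^{(m+1)s+\gamma}.$$
*For (2.1), replace $k$ by $k_m$.*

*Proof.* Write $t=t_0$ and $\mu=\mu_0^{\{0\}}$. The symmetries give an expansion
$$\mu=\sum\hat\mu_{mj}\,e^{i(m\psi_0-2\pi jt)},\qquad\hat\mu_{-m,-j}=-\hat\mu_{mj}.$$
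It suffices to consider $j\ge0$. For $0\le\eta\le\theta$, move the contour in $\psi$ to the edge of the admissible set with $s_1=s-\gamma$. This is possible because $b\,g(\theta)=\theta-s<2s$. We obtain
$$|\hat\mu_{mj}|\le C\zeta^{\Gamma-(\gamma+o(1))|m|},\qquad\Gamma=j\eta+|m|s-\max(m,0)\,b\,g(\eta).\tag{2.8}$$
At central points the mode $(m,j)$ has modulus at most $\zeta^{-js}e^{O(|m|)}$. The excess $\Gamma-(j+1)s$ is as follows.

| Modes | $\eta$ | Excess |
|---|---|---|
| $m\le0$ | $\theta$ | $(\lvert m\rvert-1)s+j(\theta-s)$ |
| $1\le m\le j$ | $\theta$ | $(m-1)s+(j-m)(\theta-s)$ |
| $m>j=0$ | $0$ | $(m-1)s$ |
| $m>j\ge1$ | small, fixed | at least $(m-j-1)(s-bg(\eta))+j(\eta-2bg(\eta))$ |

By (1.4), the excess is at least $c(|m|+j)$ for some $c>0$, except for $(0,0)$, $(\pm1,0)$ and $(1,1)$. The coefficient $\hat\mu_{00}$ vanishes. Summing over the other modes proves the first assertion.

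By Lemma 1, $\mu$ is bounded and holomorphic for $|k|e^S+\|R\|<\varepsilon^{11}$. Therefore, on $\mathcal B$,
$$\mu-\mu|_0-k\,\partial_k\mu|_0\preceq\zeta^{2\gamma},$$
where $|_0$ means $k=R=0$.

The function $\mu|_0$ does not depend on $\psi$. It is odd and 1-periodic in $t$, and bounded for $|\eta|<1.3$. So $\mu|_0$ and its derivative are $O(\zeta^{0.1})$ for $|\eta|<\theta$. The same bound holds for $\sum_nX'\chi-D$.

Let $L$ be the linearization at $X$, which is symmetric. Differentiating (2.6) in $t$ gives $LX'=-\varepsilon^2\partial_t(\mu|_0\chi)$. Now differentiate (2.6) in $k$ and pair with $X'$:
$$k\,\partial_k\mu|_0-\frac k{\varepsilon^2D}\sum_nX'(n-t)\sin\phi_n\preceq\zeta^{\gamma+0.1}.$$
By Poisson summation, the last sum equals $\sum_mM_m\sin(\psi_0-2\pi mt)$. For (2.1), the corresponding integral of the two forcing terms is $\sum_{m=0,1}k_mM_m\sin(\psi_0-2\pi mt)$.

The total error is thus $\preceq\zeta^{2\gamma}$ on the admissible set. Apply to it the contour shifts (2.8), with $\Gamma=s$ for the mode $(1,0)$ and $\Gamma=2s$ for the mode $(1,1)$. ∎

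**Lemma 3.** *Let $E_+=e^{-\tilde\sigma(t_1-t_0)}$ and $E_-=e^{-\tilde\sigma(t_0-t_{-1})}$. At central points,*
$$\mu_0^{[-1,1]}-\mu_0^{\{0\}}=Q\,(E_+-E_-)+O(\zeta^{s+c_0}).$$
*The constant $Q=12+o(1)$ depends only on $\mathcal E^0$, and does so holomorphically.*

*Proof.* Denote the left-hand side by $I$.

*Step 1: averaging.* On the strip of width $s_1=2s/3$, Fourier decay in $\psi$ shows that $\mathcal E-\mathcal E^0$ has norm $\preceq\zeta^{s/3-\gamma}$. So Lemma 1 applies to $\mathcal E^0+z(\mathcal E-\mathcal E^0)$ for $|z|\le\zeta^{-s/4}$, and part (c) gives $|I|\le\zeta^{7s/8}$. By Schwarz's lemma, the values of $I$ at $z=0$ and $z=1$ differ by $O(\zeta^{9s/8})$. We may therefore assume that $\mathcal E=\mathcal E^0$.

*Step 2: tails.* Consider one kink, with $|\eta|<\theta$, or with $|\eta|<1.3$ if $R=0$. Since $L_\infty$ annihilates $e^{\pm\tilde\sigma n}$,
$$\mathcal E^0(X_0)=O(\varepsilon^3e^{-1.8\varepsilon|n-t|}).$$
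Lemma 1(a) then gives $\|u\|_{W,2}=O(\varepsilon)$ for $W=e^{-0.9\varepsilon|n-\operatorname{Re}t|}$. Inserting this in (2.6) gives $L_\infty u=O(\varepsilon^3e^{-1.8\varepsilon|n-t|})$.

Shifting the Fourier integral past the poles $\pm\tilde\sigma$ shows that the Green function of $L_\infty$ is $ce^{-\tilde\sigma|n|}+O(\varepsilon^{-1}e^{-1.6\varepsilon|n|})$, with $c=O(\varepsilon^{-1})$. Consequently,
$$u_n=c_\pm(t)e^{\mp\tilde\sigma(n-t)}+O(\varepsilon e^{-1.5\varepsilon|n-t|})\qquad\text{for }\pm(n-\operatorname{Re}t)\ge0,\tag{2.9}$$
where $c_\pm=O(\varepsilon)$ are holomorphic and 1-periodic.

*Step 3: superposition.* Let $x^{(i)}=\bar x^{\{i\}}+u^{\{i\}}$ for $i=0,\pm1$. Put $v_\pm=x^{(\pm1)}\mp\pi$ and $\tilde x=x^{(0)}+v_++v_-$. The residual
$$\varrho=\mathcal E^0(\tilde x)-\sum_i\mathcal E^0(x^{(i)})$$
is bounded by products of the tails of distinct kinks, so $\varrho\preceq\zeta^s$. The same bound holds for $\langle\chi_i,u^{\{i'\}}\rangle$ when $i\ne i'$. By Lemma 1(a) with $W=1$, the three-kink solution and its multipliers differ from $\tilde x$ and the one-kink multipliers by $\preceq\zeta^s$.

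Regard the equation for this difference as a problem (2.5) for kink $0$ alone. Its multiplier is $I$. Take $L$ to be the linearization at $x^{(0)}$, and $W=e^{\varepsilon|n-\operatorname{Re}t_0|/2}$. The terms in $\chi_{\pm1}$, and the change of linearization, have $W$-norm $\preceq\zeta^{3s/2}$.

In the block $I_0$ we have
$$\varrho=(L-L_\infty)(v_++v_-)+O(|v_+|^2+|v_-|^2),$$
and outside this block $W^{-1}\preceq\zeta^{s/4}$. By (2.9), up to errors of $W$-norm $\preceq\zeta^{5s/4}$, the data of the problem are therefore
$$f=-\varepsilon^{-2}E_+\,(4+c_-(t_1))\,(L-L_\infty)e^{\tilde\sigma(n-t_0)},\qquad c=-E_+\,c_-(t_1)\,\langle\chi_0,e^{\tilde\sigma(n-t_0)}\rangle,$$
plus the mirror terms in $E_-$. By linearity,
$$I-Q_+(t_0,t_1)E_+-Q_-(t_0,t_{-1})E_-\preceq\zeta^{5s/4}.$$

The functions $Q_\pm$ are bounded, holomorphic and 1-periodic in each variable for $|\eta_i|<\theta$. At central points they equal their means up to $O(\zeta^{\theta-s})$. These means are opposite, by reversal. Finally, $\varepsilon^{-2}(L-L_\infty)$ tends to $2Y^2$, so (2.7) gives
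$$Q_+\to\tfrac34\cdot8\int\operatorname{sech}^3w\;e^w\,dw=12 .\qquad∎$$

### D. Renormalization transformation $\mathcal R$

We introduce new variables $(x',\psi')$ by
$$\psi=a\psi',\qquad t_j=jT_0+(x_j'+\psi)/\alpha.\tag{2.10}$$
Then
$$\psi_0=-x_0',\qquad\psi_0-2\pi t_0=-(\Lambda x_0'+\psi').$$
It follows that (2.10) maps every $\mathcal D_r$ to central points. Set
$$\beta'=\frac{\tilde\sigma}\alpha,\qquad Z=-\frac{e^{\tilde\sigma T_0}}{Q\beta'},\qquad K'=-ZB_0,\qquad k'=-ZB_1 .$$
With these choices, $ZQ(E_+-E_-)=\Delta_{\beta'}x_0'$. Define
$$R'^1=Z\mu_0^{[-1,1]}-\Delta_{\beta'}x_0'-K'\sin x_0'-k'\sin(\Lambda x_0'+\psi'),$$
$$R'^r=Z\big(\mu_0^{[-r,r]}-\mu_0^{[1-r,r-1]}\big)\qquad(r\ge2).$$
The renormalization transformation is $\mathcal R(F)=(K',k',\beta',R')$.

The new remainder has the required symmetries.

- The change $\psi'\mapsto\psi'+2\pi$ is the old shift $(t,\psi)\mapsto(t+1,\psi+\alpha)$.
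- The change $(x',\psi')\mapsto(x'+2\pi,\psi'-2\pi/a)$ is $\psi\mapsto\psi-2\pi$. Recall that $1/a=\Lambda-1$.
- The new reversal is the old one.

Relabeling the kinks, $(t_j,\psi)\mapsto(t_{j+1},\psi+2\pi\Lambda)$, gives $(x'_{j+1}+2\pi(p-1),\ \psi'+2\pi\Lambda/a)$. By (1.5) and the first two symmetries, this is equivalent to $(x'_{j+1},\psi'-\alpha)$.

Together with Lemma 1(c), this shows that $\mathcal E_j'=Z\mu_j^{\mathbb Z}$ for every $j$. Thus $\Pi_F(x')=\bar x+u^{\mathbb Z}$ satisfies
$$\mathcal E(\Pi_Fx',\psi)=\varepsilon^2Z^{-1}\sum_j\mathcal E_j'(x',\psi')\,\chi_j.\tag{2.11}$$
This identity is the sense in which $\mathcal R$ is exact: $x'$ solves the renormalized equation if and only if $\Pi_Fx'$ solves the original one.

Since $|Z|=\zeta^{-s+o(1)}$, Lemmas 2 and 3 give $R'^1\preceq\zeta^{c_0}$. Lemma 1(c) gives $|R'^r|\le\zeta^{sr/4}$ for $r\ge2$. We now fix $\gamma$ so small that $\|R'\|\le\zeta^{4\gamma}$.

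By Schwarz's lemma, setting $R=0$ changes $\tilde\sigma$ and $Q$ by $\preceq\zeta^{3\gamma}$. Hence $\mathcal R$ is holomorphic on $\mathcal B$, and
$$K'-kG_0\preceq\zeta^{\gamma},\qquad k'-kG_1\preceq\zeta^{s+\gamma},\qquad\beta'-\sigma/\alpha\preceq\zeta^\gamma,\qquad\|R'\|\le\zeta^{4\gamma},\tag{2.12}$$
where
$$G_m(\xi,\beta)=\frac{\alpha\,e^{\sigma T_0}M_m}{\varepsilon^2\sigma DQ}\bigg|_{R=0}.$$
The same construction maps (2.1) to an equation (2.2). The bounds (2.12) then hold with $k_0G_0$ and $k_1G_1$ in place of $kG_0$ and $kG_1$, and with $X=X_0$.

## III. RENORMALIZATION FLOW

### A. The Melnikov integrals

The functions $G_m$ make sense for complex $q$, since $X$, $D$ and $Q$ do not involve $q$.

**Lemma 4.** *Let $|\xi|<\ell^2$, $|\beta|<1$ and $|q-T_*|<2C_0/\varepsilon$, and put $w=\alpha/\sigma$. Then, for both (2.1) and (2.2),*
$$\ln M_1=-\frac{2\pi s}\varepsilon-\frac\ell2+\frac\theta s\,\xi+O(1),\qquad\Lambda M_0=\rho(w)\cos\Phi+O(\varepsilon).$$
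*For real parameters $M_1>0$. The functions $\rho$ and $\Phi$ are the analytic continuations of*
$$\rho(w)=2e^{\pi w/2}|\Gamma(1-iw)|,\qquad\Phi=w\ln(4\Lambda)-\pi\Lambda+\frac\pi2+\arg\Gamma(1-iw),$$
*where $\Gamma$ now denotes Euler's function.*

*Proof.* By (2.9), $X-X_0=O(\varepsilon|Y|)$. By Cauchy's estimate, $X'-X_0'=O(\varepsilon^2|Y|)$.

For $M_1$, integrate along $\tau=(u-i\theta)/\varepsilon$ with $u$ real. The exponent is $(2\pi/\varepsilon)P(u)+P_1(u)$, where
$$P(u)=ib\,\big(2\arctan e^{u-i\theta}-\tfrac\pi2\big)-i(u-i\theta).$$
By (2.4), $\operatorname{Re}P$ decreases with $|u|$. Also $P(0)=-s$, $P'(0)=0$ and $P''(0)=-\tan\theta$.

The remainder satisfies $\operatorname{Re}P_1\le O(\ell^2)+o(1)|u|$ on the whole line, and $P_1'=O(\ell^2)$ near $u=0$. Expanding $X_0$ in $\sigma-\varepsilon=\xi/T_*$ gives $P_1(0)=\theta\xi/s+O(1)$. The amplitude $X'\,d\tau/du$ is $O(e^{-|u|/2})$, and it equals $2/b+o(1)$ at $u=0$. Laplace's method gives the first formula. For real parameters, $M_1$ and $P_1(0)$ are real because $X$ is odd, so $M_1>0$.

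For $M_0$, integrate along $\operatorname{Im}\tau=\theta/\varepsilon$. On the left half of this line put $v=4e^{\sigma\tau}$. Then
$$X+\pi=v\,(1+O(\varepsilon+|v|^2)),\qquad X'=\sigma v\,(1+O(\varepsilon+|v|^2)).$$
By (2.4), $|e^{i\Lambda X}|\le Ce^{-c|\Lambda v|}$. Replacing $X+\pi$ by $v$ therefore changes the integral by $O(\varepsilon^2)$. Extending the resulting integral to infinity gives
$$e^{-i\pi\Lambda}\int_0^{e^{i\theta}\infty}e^{i\Lambda v}(v/4)^{-iw}\,dv=\frac i\Lambda\,e^{-i\pi\Lambda}e^{\pi w/2}(4\Lambda)^{iw}\,\Gamma(1-iw).$$
The right half gives the same expression with $i$ replaced by $-i$. Adding the two proves the second formula. ∎

### B. The fixed point

We first study the three-dimensional map
$$(K,k,\beta)\mapsto(kG_0,\ kG_1,\ \sigma/\alpha).\tag{3.1}$$
Put $c_1=1+\theta/s$. Since $\sigma T_0=2\pi s/\varepsilon+\xi+O(1)$, Lemma 4 gives
$$\ln G_1=c_1\xi+\tfrac32\ell+O(1).$$
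By Cauchy's estimate, away from the boundary of the polydisc,
$$\partial_\xi\ln G_1=c_1+o(1),\qquad\partial_\beta\ln G_1=O(1),\qquad\partial_q\ln G_1=O(\varepsilon).$$
Moreover, $\sigma/\alpha=b/2+o(1)$, and its $\xi$-derivative is $O(\varepsilon)$. So for each real $q$ the equations $G_1=1$ and $\beta=\sigma/\alpha$ have a real solution $\xi_*(q)=O(\ell)$, with $d\xi_*/dq=O(\varepsilon)$.

We now choose $q$. At this solution, the definition of $\Phi$ gives
$$\partial_\xi\Phi=-\varpi\,(1+o(1)),\qquad\varpi=\frac{\varepsilon\ell}{\pi bs}.$$
Along the solution,
$$\frac{d\Phi}{dq}=-\pi\frac{d\Lambda}{dq}+O(\varepsilon^2\ell)\asymp-\varepsilon .$$
If $C_0$ is large, $\Phi$ therefore sweeps an interval of length greater than $2\pi$ as $q$ crosses its range. Between consecutive integers it moves by $O(\varepsilon)=o(\varpi)$. Hence some integer $q$ satisfies
$$\Phi=\frac\pi2-\frac s\theta\,\varpi+o(\varpi)\pmod{2\pi}.\tag{3.2}$$
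We fix this $q$. By Lemma 4 and Cauchy's estimate,
$$\Lambda M_0=\rho\,\frac s\theta\,\varpi\,(1+o(1)),\qquad\partial_\xi(\Lambda M_0)=\rho\,\varpi\,(1+o(1)),\qquad\partial_\beta(\Lambda M_0)=O(\varepsilon).$$
Consequently $G_0>0$, and
$$\partial_\xi\ln G_0=c_1+o(1),\qquad\partial_\beta\ln G_0=O(1).$$
Taking $k=K/G_0$ gives a fixed point of (3.1). It has $y=O(\ell)$, so it lies well inside $\mathcal B$.

Let $\lambda_0=d\xi/d\ln K=(\pi s/\varepsilon)(1+o(1))$. In the coordinates $(\xi,y,\beta)$, the Jacobian of (3.1) at the fixed point is
$$\mathcal J=\begin{pmatrix}\lambda_0(c_1+o(1))&\lambda_0&O(\lambda_0)\\c_1+o(1)&1&O(1)\\O(\varepsilon)&0&0\end{pmatrix}.$$
Its characteristic polynomial is
$$\lambda^3-\lambda_0(c_1+o(1))\lambda^2+o(\lambda_0)\lambda+o(\lambda_0).$$
Two eigenvalues tend to zero, and the third is
$$\delta=\frac{\pi(s+\theta)}{\varepsilon}\,(1+o(1))=\Big(\frac{\pi(s+\theta)}{2s/b-\pi b}+o(1)\Big)\,p .$$

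We return to $\mathcal R$, using the coordinates $(\xi,y,\beta,\zeta^{-3\gamma}R)$. On the ball of radius $\varepsilon^3$ around this fixed point, with $R=0$ at the center, (2.12) and Cauchy's estimate show that $\mathcal R$ is $O(\zeta^{\gamma/2})$-close in $C^1$ to the map (3.1) extended by $R'=0$.

By Cramer's rule, the resolvent of $\mathcal J\oplus0$ on the circles $|\lambda|=1/2$ and $|\lambda|=1$ is bounded by a power of $1/\varepsilon$. The second derivatives of (3.1) obey a bound of the same kind. The contraction principle therefore gives a fixed point $F_*$ of $\mathcal R$ at distance $\preceq\zeta^{\gamma/2}$ from the center. It is real by uniqueness.

The derivative $D\mathcal R(F_*)$ is exponentially close to $\mathcal J\oplus0$. Its spectrum thus consists of one simple eigenvalue, with the asymptotics of $\delta$ above, and a subset of $|\lambda|\le1/2$. This proves part 1.

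With the same bounds, the stable manifold theorem gives a local stable manifold $W^s$. It is an analytic graph of small slope over the stable subspace, in a ball whose radius is a fixed power of $\varepsilon$.

The choice (3.2) is what produces codimension one. If $\cos\Phi\ge1/2$ instead, then $\partial_\xi\ln G_0=1+o(1)$. The same calculation then gives a second unstable eigenvalue, $-\theta/s+o(1)$.

### C. The critical surface

For (2.1), choose $\sigma$ equal to its value at the fixed point of (3.1). Lemma 4 and (3.2) hold for this equation too, because $\Phi$ does not depend on $\beta$. Its coefficients $G_0$ and $G_1$ are therefore positive, and comparable to those of (2.2).

Hence the map
$$(\sigma,k_0,k_1)\mapsto(k_0G_0,\ k_1G_1,\ \sigma/\alpha)$$
reaches the fixed point of (3.1), at values of $k_0$ and $k_1$ comparable to $k$. In the coordinates $(\xi,\ln k_0,\ln k_1)$ and $(\xi,y,\beta)$ it is a local diffeomorphism. Its first two derivatives, and those of its inverse, are bounded by powers of $1/\varepsilon$.

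By (2.12), the renormalized family (1.2) thus contains a three-dimensional disc, of radius a power of $\varepsilon$, that is exponentially $C^1$-close to the space $R=0$. The unstable direction of $\mathcal J\oplus0$ lies in that space. So the disc meets $W^s$ transversally, in an analytic surface. Its real part defines $\Sigma$, which proves part 2. On $\Sigma$, we have $f_1\sim\varepsilon^2$, while $f_2$ and $f_3$ equal $\zeta^{s+o(1)}$.

### D. The critical tori

Take a Hamiltonian on $\Sigma$. Let $\Pi_0,\Pi_1,\dots$ be the maps $\Pi_F$ along its renormalization orbit, with $\Pi_0$ belonging to (2.1). We use real sequences and the supremum norm.

By Lemma 1(b) and Cauchy's estimate, the derivative of $u^{\mathbb Z}$ with respect to the positions $t$ is $O(\varepsilon^2)$. Also $\max X_0'=2\tilde\sigma$ and $2\tilde\sigma/\alpha=b+o(1)$. At fixed $\psi'$ it follows that
$$c\,\|x'-\tilde x'\|\le\|\Pi_ix'-\Pi_i\tilde x'\|\le\tfrac12\|x'-\tilde x'\|.\tag{3.3}$$
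The upper bound always holds. The lower bound holds for $\|x'-\tilde x'\|\le20$, with $c>0$ independent of $p$. To see it, choose a kink whose displacement is at least half the supremum, and evaluate at the site nearest to it. There $X_0'\ge c'\varepsilon$ along the whole displacement, and the other kinks contribute an exponentially small relative amount.

*Existence.* Consider a linear motion $\underline x(n)=x_*+2\pi n/T$, with phase $\psi$. It crosses $2\pi j$ at time $t_j=jT-Tx_*/2\pi$. By (2.10) and (1.5), these times correspond to another linear motion with the same slope, and with
$$x_*'=-aT\,x_*-\psi,\qquad\psi'=\psi/a .$$
Let $\underline x^{(i)}$ be the successive images of $\underline x$. Then $\|\Pi_i\underline x^{(i+1)}-\underline x^{(i)}\|\le\pi+o(1)<4$. By (3.3), the limits
$$x^{(i)}=\lim_{m\to\infty}\Pi_i\cdots\Pi_{m-1}\,\underline x^{(m)}$$
exist, uniformly in $(x_*,\psi)$. They satisfy $x^{(i)}=\Pi_ix^{(i+1)}$ and $\|x^{(i)}-\underline x^{(i)}\|\le8$.

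By (2.11), each application of $\Pi$ multiplies the residual of the equation by an exponentially small factor. So every $x^{(i)}$ is an exact solution.

The construction is continuous in $(x_*,\psi)$, and it commutes with the two periodicities and the shift. Hence $x^{(0)}-\underline x=h(\boldsymbol\vartheta)$ for a continuous function $h$ on $\mathbb T^3$, where $\boldsymbol\vartheta$ denotes the angles of the linear motion. This function solves (1.3), and the equation implies that $\boldsymbol\omega_0\cdot\partial h$ is continuous. In the same way, for $i\ge1$, the difference $x^{(i)}-\underline x^{(i)}$ samples a continuous function on $\mathbb T^2$ along a minimal translation.

*Embedding.* Change $x_*$ by $d$ at fixed $\psi$. This moves $\boldsymbol\vartheta$ by $d\,\boldsymbol\Omega$. Let $d_i$ be the distance between the two resulting solutions at level $i$. By unique ergodicity, the time average of their difference has modulus $(aT)^i|d|$. Therefore
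$$(aT)^i|d|\le d_i\le(aT)^i|d|+16.\tag{3.4}$$
Suppose two points of $\mathbb T^3$ have the same image in phase space. They differ by some $d\,\boldsymbol\Omega$ and give the same orbit, so $d_0=0$ and $d=0$. The torus is thus embedded.

*Lack of regularity.* For small $d>0$, choose $m$ with $(aT)^{-m-1}<d\le(aT)^{-m}$. By (3.4), $1/(aT)\le d_m\le17$. The upper bound in (3.3) gives $d_i\le17$ for all $i\le m$, so the lower bound applies at each of these levels. It gives
$$\sup|h(\cdot+d\,\boldsymbol\Omega)-h|\ \ge\ d_0-d\ \ge\ \frac{d^{\,\nu}}{aT}-d,\qquad\nu=\frac{\ln(1/c)}{\ln(aT)}.$$
Since $aT\asymp p$, we have $\nu=O(1/\ln p)$. So $h$ is not Hölder continuous with any exponent above $\nu$.

*Uniqueness.* Let $\tilde h$ be another continuous solution of (1.3). Its translates $\tilde h_\lambda=\lambda+\tilde h(\cdot+\lambda\boldsymbol\Omega)$ are also solutions. By continuity, $\min(\tilde h_\lambda-h)=0$ for some $\lambda$. At a minimum point, the two corresponding solutions of (2.1) have the same position and velocity. They agree along a dense orbit, so $\tilde h_\lambda=h$. This proves part 3. ∎

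## IV. CONCLUSION

The picture that Chandre and MacKay obtained from an approximate scheme, a hyperbolic fixed point with a codimension-one stable manifold, holds for an exact renormalization of infinitely many cubic frequency vectors. Hamiltonians with three resonances cross this manifold. On it they carry a non-smooth invariant torus, whose successive renormalized equations converge to the same fixed point.

The number of unstable directions depends on the arithmetic. With the same $p$, other values of $q$ give two.

Three questions remain open here. We have not treated small values of $p$, which include the field of Ref. [1]. We have not proved that the torus is analytic on one side of $\Sigma$ and absent on the other. Finally, the fixed point contains exponentially small terms of every range, and we have not expressed it as a Hamiltonian.

## References

[1] C. Chandre and R. S. MacKay, *Approximate renormalization for the break-up of invariant tori with three frequencies*, arXiv:nlin/0001033.

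[2] C. Chandre and H. R. Jauslin, J. Math. Phys. **39**, 5856 (1998).

[3] H. Koch, Ergodic Theory Dynam. Systems **19**, 475 (1999).

[4] H. Koch, *A renormalization group fixed point associated with the breakup of golden invariant tori*, Discrete Contin. Dyn. Syst. **11** (2004); *Existence of critical invariant tori*, Ergodic Theory Dynam. Systems **28** (2008); *On hyperbolicity in the renormalization of near-critical area-preserving maps*, Discrete Contin. Dyn. Syst. **36** (2016).

[5] R. S. MacKay, J. D. Meiss and J. Stark, Phys. Lett. A **190**, 417 (1994); C. Chandre and H. R. Jauslin, arXiv:chao-dyn/9807007.

[6] C. Chandre, J. Laskar, G. Benfatto and H. R. Jauslin, arXiv:nlin/0105027.

[7] T. Blass and R. de la Llave, arXiv:1301.0823; A. P. Bustamante and C. Chandre, arXiv:2109.12235.

[8] B. V. Chirikov, Phys. Rep. **52**, 263 (1979).

[9] V. L. Pokrovsky, J. Physique **42**, 761 (1981); P. Bak, Rep. Prog. Phys. **45**, 587 (1982).

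[10] X.-B. Lin, Proc. Roy. Soc. Edinburgh A **116**, 295 (1990); B. Sandstede, Trans. Amer. Math. Soc. **350**, 429 (1998).

[11] A. Delshams, M. Gonchenko and P. Gutiérrez, *Exponentially small splitting of separatrices associated to 3D whiskered tori with cubic frequencies*, arXiv:1906.01439.
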